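\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[Dimension formula for dissipative attractors]
{Dimension formula for dissipative attractors\\ without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary $C^\infty$ surface diffeomorphism, we show that the Hausdorff and
box dimensions of any infinite attractor on which area is contracted coincide.
Their common value is one plus the largest ratio of entropy to contraction rate
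among ergodic measures, and it varies continuously with the map. No hyperbolicity
or genericity is assumed, so the result applies to H\'enon attractors at all
dissipative parameters. It fails in every class of finite smoothness. We prove the
corresponding formula for volume contracting three-dimensional flows with positive
entropy, such as the Lorenz flow, and for the backward Julia set of every
dissipative complex H\'enon map. Without assuming dissipation, we also determine the
Hausdorff dimension of the set of points with a positive Lyapunov exponent.
\end{abstract}

\maketitle

\section{Introduction}

Attractors of dissipative dynamical systems are often fractal, and dimension is the
most common measure of their size. One would like to know whether the different
notions of dimension give the same number, whether this number is determined by
entropy and Lyapunov exponents, and how it depends on the system. Farmer, Ott and
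Yorke \cite{FOY83} conjectured that the Hausdorff and box dimensions of a typical
chaotic attractor agree.

For uniformly hyperbolic sets of surface diffeomorphisms these questions have
complete answers. The two dimensions agree, are given by zeros of pressure functions,
and are continuous in the map \cite{Bow79,MM83,PV88}. Without uniform hyperbolicity
there is a general theory for the dimension of invariant \emph{measures}
\cite{LY85,You82}, but for the attractor itself the general results are inequalities.
Measures give lower bounds, and the Lyapunov dimension gives an upper bound
\cite{DO80,Hun96,Led81,Leo02} which is usually not sharp. Exact formulas in the
presence of tangencies have required a detailed model of the dynamics. For strongly
dissipative H\'enon-like maps at the first bifurcation, Senti and Takahasi \cite{ST16}
computed the dimension of the unstable slice of the non wandering set, and Takahasi
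\cite{Tak14} that of the level sets of the Lyapunov exponent. Matheus, Palis and Yoccoz
\cite{MPY21} treated the stable sets of certain non-uniformly hyperbolic horseshoes.
For geometric Lorenz attractors and their relatives, the Hausdorff dimension is known
to exceed two \cite{MPR20,RV26}. We know of no earlier formula which applies to the
H\'enon attractor at the classical parameters, or across an interval of parameters
with persistent tangencies.

We answer the three questions for all smooth dissipative systems of the dimensions
in which the examples of H\'enon and Lorenz live. Let $f$ be a $C^\infty$
diffeomorphism of a manifold $M$ without boundary, not necessarily compact. By an
\emph{attractor} we mean a set
$$\Lambda=\bigcap_{n\geq0}f^nK,$$
where $K$ is a nonempty compact set with $fK\subset\interior K$. Transitivity is not
required. We call $\Lambda$ \emph{dissipative} if $|\det Df^n|<1$ on $\Lambda$ for
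some $n\geq1$. Maps and vector fields carry the topology of $C^\infty$ convergence on
compact sets, and the attractor of a nearby system is the one defined by the same $K$.

For an ergodic probability measure $\mu$, let $h(\mu)$ denote its entropy, and
$\lambda^s(\mu)$, $\lambda^u(\mu)$ its smallest and largest Lyapunov exponents. On a
dissipative attractor $\lambda^s$ is negative and bounded away from zero. Set
\begin{equation}\label{ts}
t^s=\sup\left\{\frac{h(\mu)}{|\lambda^s(\mu)|}\colon \mu\text{ is ergodic and }
\mu(\Lambda)=1\right\}.
\end{equation}
This is the unique zero of the pressure function
$t\mapsto\sup_\mu(h(\mu)+t\lambda^s(\mu))$. We write $\dim_H$, $\dim_B$ and
$\overline{\dim}_B$ for the Hausdorff, box and upper box dimensions. A formula for
$\dim_B$ includes the assertion that this dimension exists.

\begin{theorema}
Let $\Lambda$ be a dissipative attractor of a $C^\infty$ surface diffeomorphism $f$.
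Unless $\Lambda$ is a finite set,
$$\dim_H\Lambda=\dim_B\Lambda=1+t^s.$$
The supremum in \eqref{ts} is attained, and $t^s$ depends continuously on $f$.
\end{theorema}

Ruelle's inequality for a maximizing measure gives $t^s<1$. Hence the dimension of
$\Lambda$ fails to be an integer if and only if the topological entropy
$h_{\rm top}(f|\Lambda)$ is positive.

Theorem A applies to every attractor of the H\'enon map
$$(x,y)\mapsto(1-ax^2+y,\,bx),\qquad 0<|b|<1.$$
This includes the Benedicks--Carleson attractors \cite{BC91}, and parameters with
infinitely many sinks. Since $|\lambda^s|=\lambda^u+\log(1/|b|)$, we obtain in particular
$$\dim_B\Lambda\leq1+\frac{h_{\rm top}(f|\Lambda)}{h_{\rm top}(f|\Lambda)+\log(1/|b|)}.$$
At $(a,b)=(1.4,0.3)$ the theorem gives the dimension of the maximal invariant set in
H\'enon's trapping region; it does not decide whether this set is transitive.
A formula of this kind, written in terms of periodic orbits, was proposed for chaotic
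attractors in \cite{GOY88}.
\medskip

\noindent{\it Remark.}
Infinite smoothness is necessary. For each finite $k$ there is a dissipative attractor
of a $C^k$ surface diffeomorphism with zero entropy and
$\dim_H\Lambda=1<\overline{\dim}_B\Lambda$ (Sect.\ref{finite}). On the other hand, a
trapping region is not essential. The formula holds for the local unstable set of any
dissipative isolated invariant set with positive entropy (Proposition \ref{main}).
\medskip

For flows we allow equilibria of any kind, and assume neither a cross-section nor an
invariant foliation.

\begin{theoremb}
Let $f$ be the time-one map of a complete $C^\infty$ vector field on a three-dimensional
manifold, and let $\Lambda$ be a dissipative attractor. If $h_{\rm top}(f|\Lambda)>0$, then
$$\dim_H\Lambda=\dim_B\Lambda=2+t^s.$$
Otherwise $\overline{\dim}_B\Lambda\leq2$. The supremum in \eqref{ts} is attained, and
$t^s$ depends continuously on the vector field.
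\end{theoremb}

The Lorenz equations
$$\dot x=\sigma(y-x),\qquad \dot y=rx-y-xz,\qquad \dot z=xy-bz$$
have a dissipative global attractor for all $\sigma,r,b>0$. By Theorem B, the set of
parameters with positive entropy is open, and on this set the two dimensions agree and
are continuous. It contains the classical parameters by \cite{Tuc02}.

The same proof works over the complex numbers. A \emph{complex H\'enon map} is a finite
composition of maps $(z,w)\mapsto(P_j(z)-b_jw,z)$ of $\mathbb C^2$, where $b_j\neq0$ and
$P_j$ is a polynomial of degree at least two. Its backward Julia set $J^-$ is the
boundary of the set of points with bounded backward orbits. Here we define $t^s$ by
taking the supremum in \eqref{ts} over all ergodic measures with compact support.

\begin{theoremc}
For any complex H\'enon map with $\prod_j|b_j|<1$, and any sufficiently large closed
bidisc $K=\{|z|,|w|\leq R\}$,
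$$\dim_HJ^-=\dim_B(J^-\cap K)=2+t^s.$$
For fixed degrees, this number depends continuously on the coefficients.
\end{theoremc}

For hyperbolic maps the formula goes back to Verjovsky and Wu \cite{VW96}. The
continuity contrasts with one complex variable, where the dimension of the Julia set
is discontinuous in the parameter \cite{Shi98}.

Finally we drop the dissipation and return to the sets studied in \cite{Tak14}.
Let $M$ be compact, and set
$$\bar\lambda(x)=\limsup_{n\to\infty}\frac1n\log\|D_xf^n\|,\qquad
t^u=\sup\left\{\frac{h(\mu)}{\lambda^u(\mu)}\colon\mu\text{ is ergodic},\ h(\mu)>0\right\}.$$

\begin{theoremd}
Let $M$ be a closed manifold of dimension $d$. Let $f$ be a $C^\infty$ diffeomorphism
with $d=2$, or the time-one map of a $C^\infty$ vector field with $d=3$.
\begin{itemize}
\item[(a)] If $h_{\rm top}(f)>0$, then $\dim_H\{\bar\lambda>0\}=d-1+t^u$. Otherwise
$\dim_H\{\bar\lambda>0\}\leq d-1$.
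\item[(b)] There is an ergodic SRB measure with positive entropy if and only if
$\dim_H\{\bar\lambda>\beta\}=d$ for some $\beta>0$.
\end{itemize}
\end{theoremd}

Burguet \cite{Bur24} and Buzzi, Crovisier and Sarig \cite{BCS23} obtained an SRB measure
on surfaces when $\{\bar\lambda>0\}$ has positive area; see \cite{BOB25} for higher
dimensions. Part (b) shows that full dimension of one set $\{\bar\lambda>\beta\}$ is enough.

The lower estimates in these theorems follow a classical argument of Manning
\cite{Man81}. The main point is the upper estimate, which has to account for every
point of the attractor, typical for a measure or not. Dissipation forces
$\|D_xf^{-n}\|$ to grow exponentially at all these points. However, the growth along a
given direction can be undone near a tangency, and in our generality there is no
critical set with which to control such losses as in \cite{BC91,Tak14}. We argue as follows:

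\begin{itemize}
\item a box of size $r$ which meets the attractor contains a box of size $r^{1+o(1)}$ on
which some backward iterate stretches one coordinate direction by about $1/r$. This
reduces box counting to an estimate on curves (Sect.\ref{bernstein} and Sect.\ref{boxes});
\item to locate a point on a curve it is enough, up to a small exponential factor, to know
its orbit at the times when the derivative breaks its previous record
(Sect.\ref{straight} and Sect.\ref{records});
\item the deficit from the record is added to the phase space as a new coordinate. The growth
of the record is then a Birkhoff sum of a continuous function, and a limit of empirical
measures has the required ratio of entropy to exponent (Sect.\ref{measure}).
\end{itemize}

The second step rests on Yomdin's method \cite{Yom87}, in the form with bounded
distortion due to Burguet \cite{Bur12,Bur24}. The principle that stretches of orbit
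without net expansion carry no entropy comes from the neutral blocks of Buzzi,
Crovisier and Sarig \cite{BCS22}. On surfaces, the attainment and upper semi-continuity
of $t^s$ can also be deduced from their work. What is new is that $t^s$ bounds the
dimension of the whole set. We prove all the estimates on curves that we use.

Sect.2 contains the upper and lower estimates, in a form common to all the theorems.
In Sect.3 we deduce the theorems and construct the example of finite smoothness.

\section{Preliminaries}
The results of this section concern forward iterates of a map $g$. They will be applied to
$g=f^{-1}$ for Theorems A, B, C, and to $g=f$ for Theorem D.

\subsection{Setting and constants}\label{setting}
Let $g$ be a $C^\infty$ diffeomorphism of a manifold $M$ of real dimension $d$, of one
of the following types:
\begin{itemize}
\item[(S)] $d=2$;
\item[(F)] $d=3$, and $g$ is the time-one map of a $C^\infty$ flow $(g^\tau)_{\tau\in\mathbb R}$;
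\item[(C)] $M=\mathbb C^2$, $d=4$, and $g$ is holomorphic.
\end{itemize}
Put $\mathbb F=\mathbb R$, $\kappa=1$ in cases (S), (F), and $\mathbb F=\mathbb C$,
$\kappa=2$ in case (C). We regard $M$ as a closed submanifold of some $\mathbb F^{d'}$
and use Euclidean norms and distances. To speak of higher derivatives, we extend maps of
$M$ to a tubular neighborhood by composing with the nearest point projection.

Fix a compact set $K\subset M$, a number $A>0$, and a sequence $g_i\to g$ of maps of the
same type, possibly constant. Fix compact sets $K_1,K_2\subset M$ with
$K\subset\interior K_1$ and $K_1\subset\interior K_2$. Choose $L\geq2$ such that
$$L^{-1}|v|\leq|D_xg\,v|\leq L|v|\qquad(x\in K_2,\ v\in T_xM),$$
and the same holds for every $g_i$. The derivatives of each order of these maps are
uniformly bounded on $K_2$. Sect.\ref{bernstein}--\ref{records} use only these bounds, so
their results hold for $g$ and all $g_i$ with the same constants. We write $C$, $c$ for
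positive constants depending on the data just fixed, with subscripts for further dependence.

Let $\Delta=[0,1]^\kappa\subset\mathbb F$, so that $\Delta^{d/\kappa}=[0,1]^d$. Cover $K$
by the images of finitely many $C^\infty$ embeddings $\xi\colon\Delta^{d/\kappa}\to M$, which
are complex affine in case (C). Let $\Gamma$ be the family of \emph{coordinate curves}
$\gamma\colon\Delta\to M$ obtained from them by freezing all variables but one. On $\Gamma$
the derivatives of each order are uniformly bounded, and $|\gamma'|\geq c$.

\subsection{Facts from smooth ergodic theory}\label{facts}
Let $\mathcal M^+(g,K)$ be the set of ergodic probability measures of $g$ which are
supported in $K$ and have positive entropy. For such $\mu$ the largest Lyapunov exponent is
\begin{equation}\label{kingman}
\chi(\mu)=\lim_{N\to\infty}\frac1N\int\log\|Dg^N\|d\mu=\inf_{N\geq1}\frac1N\int\log\|Dg^N\|d\mu.
\end{equation}
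Set
$$t(g,K)=\sup\{h(\mu)/\chi(\mu)\colon\mu\in\mathcal M^+(g,K)\},\qquad\sup\emptyset=0.$$
We use the following facts about $\mu\in\mathcal M^+(g,K)$. They involve only a
neighborhood of $\supp\mu$, so compactness of $M$ is not needed.

\begin{itemize}
\item[(E1)] The number $\chi(\mu)$ is the only positive exponent. It has multiplicity
$\kappa$, and $h(\mu)\leq\kappa\chi(\mu)$. There is a negative exponent of multiplicity
$\kappa$. In case (F) the vector field is nonzero almost everywhere and has exponent zero.
This follows from Ruelle's inequality \cite{Rue78} for $g$ and $g^{-1}$.

\item[(E2)] For any $\delta>0$, $\mu$-a.e.\ $x$ lies in an embedded open $C^1$ disc $V(x)$ of
dimension $d-\kappa$ such that, for all $y\in V(x)$,
$$\sup_{n\geq0}|g^nx-g^ny|\leq\delta\quad\text{and}\quad
\lim_{n\to\infty}\frac1n\log\|D_yg^n\|=\chi(\mu).$$
In cases (S), (C), $V(x)$ is a small Pesin stable manifold \cite{Rue79}. The exponents are
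constant on it by the perturbation theorem \cite[Theorem 4.1]{Rue79}. In case (F) take the
union of the images of a small stable curve under $g^\tau$, for $|\tau|$ small.

\item[(E3)] (Brin and Katok \cite{BK83}.) For $\mu$-a.e.\ $x$,
$$\lim_{\delta\to0}\liminf_{n\to\infty}-\frac1n\log
\mu\{y\colon|g^jx-g^jy|\leq\delta\text{ for }0\leq j\leq n\}=h(\mu).$$

\item[(E4)] (Katok's horseshoe theorem \cite{Kat80}.) For any $\varepsilon>0$ there is a
hyperbolic horseshoe with topological entropy $>h(\mu)-\varepsilon$. In cases (S), (C) it can
be chosen in any neighborhood of $\supp\mu$, with all its invariant measures in any given
weak neighborhood of $\mu$ \cite[Theorem 3.3]{ACW21}. In case (F) it is a horseshoe for the
flow, containing no equilibrium \cite{LiY12}.
\end{itemize}
We extend entropy to finite invariant measures by homogeneity. It is then additive in the measure.

\subsection{A Bernstein-type inequality}\label{bernstein}
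As long as the first derivatives of the iterates stay bounded on a box, the second
derivatives grow at an arbitrarily small exponential rate. In this subsection $\|\cdot\|$ is the
supremum norm on $[0,1]^d$.

\begin{lemma}\label{second}
Let $k\geq3$, and let $H_0\colon[0,1]^d\to M$ be smooth with $\|D^sH_0\|\leq1$ for $1\leq s\leq k$.
Put $H_j=g^j\circ H_0$. If $H_j$ takes values in $K_2$ and $\|DH_j\|\leq1$ for $0\leq j<n$, then
$$\|D^2H_n\|\leq C_k(2L)^{n/(k-1)}.$$
\end{lemma}

\begin{proof}
We use the Landau--Kolmogorov inequality on the cube:
\begin{equation}\label{LK}
\|D^sw\|\leq C_k\|w\|^{1-\frac s{k-1}}\left(\|w\|+\|D^{k-1}w\|\right)^{\frac s{k-1}}
\qquad(0\leq s\leq k-1).
\end{equation}
Let $B_j=\max\{1,\|D^kH_j\|\}$. For $j<n$, \eqref{LK} with $w=DH_j$ gives
$\|D^sH_j\|\leq C_kB_j^{(s-1)/(k-1)}$ for $1\leq s\leq k$. By the chain rule, $D^kH_{j+1}$ is the
sum of $Dg\cdot D^kH_j$ and of terms $D^lg(D^{s_1}H_j,\ldots,D^{s_l}H_j)$ with $l\geq2$ and
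$s_1+\cdots+s_l=k$. Such a term has norm at most $C_kB_j^{(k-l)/(k-1)}$. Hence
$$B_{j+1}\leq LB_j+C_kB_j^{\frac{k-2}{k-1}}\leq2LB_j+C_k',$$
and so $B_n\leq C_k(2L)^n$. Since $\|DH_n\|\leq L$, the lemma follows from \eqref{LK} with
$w=DH_n$ and $s=1$.
\end{proof}

\subsection{Straight curves}\label{straight}
A \emph{cell} is a closed dyadic subinterval of $\Delta$ if $\kappa=1$, and a closed dyadic
subsquare if $\kappa=2$. The diameter of a cell $J$ is denoted by $|J|$. A \emph{curve} is a
smooth map $\sigma\colon J\to M$ with nowhere vanishing derivative, holomorphic in case (C).
Fix $k\geq3$.

\begin{definition}
{\rm A curve $\sigma$ is \emph{straight} on $J$ if
$$|J|^{s-1}\sup_J|\sigma^{(s)}|\leq\frac14\inf_J|\sigma'|\qquad(2\leq s\leq k).$$}
\end{definition}

This property passes to subcells and is unchanged by affine changes of variable. It
implies, for $x,y\in J$,
\begin{equation}\label{distortion}
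|\sigma'(y)|\leq\frac54|\sigma'(x)|\quad\text{and}\quad
|\sigma(y)-\sigma(x)|\geq\frac34|\sigma'(x)||y-x|.
\end{equation}
The next lemma is a variant of the inductive step in Burguet's reparametrization lemma
\cite{Bur12,Bur24}. It is important that no lower bound on the length of $\sigma$ is required.

\begin{lemma}\label{cut}
For each $p\geq1$ there is $\delta=\delta(k,p)\in(0,1)$ with the following property. Let
$\sigma$ be straight on $J$. Suppose that for some $x\in J$ we have $|J||\sigma'(x)|\leq\delta$
and $g^j\sigma(x)\in K_1$ for $0\leq j\leq p$. Then $J$ is a union of at most
$C_k\,p\,L^{2\kappa p/(k-1)}$ cells on each of which $g^p\circ\sigma$ is straight.
\end{lemma}

\begin{proof}
Rescale the variable so that $|J|=1$. Put $\alpha=\inf_J|\sigma'|\leq\delta$ and
$w=(g^p\circ\sigma)'/\alpha$. For small $\delta$ we have $g^j\sigma(J)\subset K_2$ for $j\leq p$.
The derivatives of $\sigma$ of orders $1,\ldots,k$ are bounded by $5\alpha/4$. Hence
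$(g^p\circ\sigma)^{(s)}$ differs from $Dg^p\cdot\sigma^{(s)}$ by at most $C_{k,p}\alpha^2$.
For small $\delta$ we get
\begin{equation}\label{w}
|w|\geq L^{-p}\quad\text{and}\quad|w^{(s)}|\leq2L^p\qquad(0\leq s\leq k-1).
\end{equation}
We must cover $J$ by subcells $I$ such that
\begin{equation}\label{goal}
|I|^s\sup_I|w^{(s)}|\leq\frac14\inf_I|w|\qquad(1\leq s\leq k-1).
\end{equation}

First divide $J$ into at most $CL^{2\kappa p/(k-1)}$ cells $J'$ with
$2L^p|J'|^{k-1}\leq L^{-p}/100$. Fix one of them, and let $P$ be the Taylor polynomial of $w$
of degree $k-2$ at its center. By \eqref{w},
\begin{equation}\label{taylor}
|J'|^s\sup_{J'}|(w-P)^{(s)}|\leq\frac{1}{100}\inf_J|w|\qquad(0\leq s\leq k-1).
\end{equation}
Let $\mathcal Z\subset\mathbb C$ be the set of roots of those coordinates of $P$ which are not
identically zero. It has at most $d'k$ points. Call a cell $I\subset J'$ \emph{good} if
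$$|I|\leq L^{-2p}/8\quad\text{or}\quad\dist(I,\mathcal Z)\geq100k|I|.$$
In the first case \eqref{goal} follows from \eqref{w}. In the second case, let $P_l$ be a
nonzero coordinate of $P$. The quotient $P_l^{(s)}(x)/P_l(x)$ is a sum of at most $k^s$
products of $s$ factors $(x-z)^{-1}$ with $z\in\mathcal Z$. Thus $|I|^s|P^{(s)}|\leq|P|/100$ on
$I$ for $s\geq1$. Together with \eqref{taylor} this gives
$$|I|^s\sup_I|w^{(s)}|\leq\frac3{100}\sup_I|w|\qquad(1\leq s\leq k-1).$$
The case $s=1$ yields $\inf_I|w|\geq\frac{97}{100}\sup_I|w|$, and \eqref{goal} follows again.

The maximal good cells cover $J'$. Each of them is $J'$ itself or a child of a cell which is
not good. Cells which are not good occur in at most $Cp$ generations, and there are at most
$C_k$ of them in each generation. So there are at most $C_kp$ maximal good cells.
\end{proof}

\subsection{Records of the derivative}\label{records}
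For $\gamma\in\Gamma$ and $x\in\Delta$ define
$$\ell_n(x)=\log|(g^n\circ\gamma)'(x)|\quad\text{and}\quad R_n(x)=\max_{0\leq j\leq n}\ell_j(x).$$
We call $R_n$ the \emph{record} at time $n$. In the next lemma the position of the orbit is
prescribed only in those blocks of time in which the record is broken.

\begin{lemma}\label{count}
For any $\varepsilon>0$ and all sufficiently large $p$, there are $\zeta>0$ and $C_\varepsilon>0$
with the following property. Let $\gamma\in\Gamma$, $q\geq1$, and let $X\subset\Delta$ be a finite
set with $g^n\gamma(X)\subset K_1$ for $0\leq n\leq qp$. Suppose that for each $0\leq j<q$ at
least one of the following holds:
\begin{itemize}
\item[(i)] $R_{(j+1)p}\leq R_{jp}+1$ on $X$;
\item[(ii)] $R_{(j+1)p}>R_{jp}$ on $X$, and $\diam g^{jp}\gamma(X)\leq\zeta$.
\end{itemize}
Then $X$ is a union of at most $C_\varepsilon e^{\varepsilon pq}$ sets of diameter at most
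$\exp(-\min_XR_{qp})$.
\end{lemma}

\begin{proof}
Choose $k\geq3$ with $2\kappa\log L/(k-1)<\varepsilon/2$. Let $\delta=\delta(k,p)$ be as in
Lemma \ref{cut}, and set $\zeta=\delta L^{-p}/2$. A \emph{$j$-piece} is a nonempty set
$X'\subset X$ contained in a cell $J$ such that $g^{jp}\circ\gamma$ is straight on $J$ and
$$|J|\leq\delta e^{-R_{jp}(x)}\quad\text{for all }x\in X'.$$
By the bounds on $\Gamma$, $X$ is a union of at most $C_{k,p}$ $0$-pieces. We take this number
as $C_\varepsilon$; it may depend on $p$. It suffices to show that for $j<q$ every $j$-piece $X'$
is a union of at most $e^{\varepsilon p}$ $(j+1)$-pieces.

Since $\ell_{jp}\leq R_{jp}$, Lemma \ref{cut} applies to $\sigma=g^{jp}\circ\gamma$ on $J$. It
gives at most $C_kpe^{\varepsilon p/2}$ cells $I$ on which $g^{(j+1)p}\circ\gamma$ is straight.

In case (i), divide each $I$ into $4^\kappa$ cells of diameter $|I|/4$. Since $e<4$, their
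nonempty intersections with $X'$ are $(j+1)$-pieces.

In case (ii), let $x$ maximize $R_{(j+1)p}$ on $X'$, and put $r=\delta e^{-R_{(j+1)p}(x)}$. The
record $R_{(j+1)p}(x)$ is attained at a time in $(jp,(j+1)p]$, so that
$R_{(j+1)p}(x)\leq\ell_{jp}(x)+p\log L$. By \eqref{distortion}, any $y\in X'$ satisfies
$$|y-x|\leq\frac43\zeta e^{-\ell_{jp}(x)}\leq\frac43\zeta L^pe^{-R_{(j+1)p}(x)}\leq r.$$
Keep the cells $I$ with $|I|\leq r$. Divide each of the others into cells with diameter in
$(r/2,r]$, of which at most $C$ meet $X'$. The nonempty intersections of the resulting cells
with $X'$ are $(j+1)$-pieces.

In both cases there are at most $C_kpe^{\varepsilon p/2}$ new pieces. This is at most
$e^{\varepsilon p}$ for large $p$.
\end{proof}

\subsection{Construction of an invariant measure}\label{measure}
Let $SM$ be the unit tangent bundle, $Y=SM\times[0,\infty]$, and $\pi\colon Y\to M$ the
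projection, which is proper. For $y=(x,v,u)\in Y$ define
$$\phi(y)=\log|D_xg\,v|,\qquad\psi(y)=\max\{\phi(y)-u,0\},$$
$$Ty=\left(gx,\ \frac{D_xg\,v}{|D_xg\,v|},\ \max\{u-\phi(y),0\}\right).$$
The last coordinate follows Lindley's recursion from queueing theory \cite{Lin52}. The maps
$\phi$, $\psi$, $T$ are continuous on all of $Y$. The set $\{u=\infty\}$ and its complement are
invariant, and
\begin{equation}\label{cobound}
\psi=0\ \text{ on }\{u=\infty\},\qquad\psi=\phi+u\circ T-u\ \text{ on }\{u<\infty\}.
\end{equation}
For $\gamma\in\Gamma$ and $x\in\Delta$ put $\hat\gamma(x)=(\gamma(x),\gamma'(x)/|\gamma'(x)|,0)$.
Write $S_n$ for Birkhoff sums under $T$. By induction on $n$,
\begin{equation}\label{record}
u(T^n\hat\gamma(x))=R_n(x)-\ell_n(x)\quad\text{and}\quad S_n\psi(\hat\gamma(x))=R_n(x)-R_0(x).
\end{equation}
The corresponding objects $T_i$, $\psi_i$ for $g_i$ converge to $T$, $\psi$ uniformly on compact sets.

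For $m>0$ let $E(g,\gamma,m)$ be the set of $x\in\Delta$ for which there is $0\leq n\leq2Am$ with
$$\ell_n(x)\geq m\quad\text{and}\quad\dist(g^j\gamma(x),K)\leq m^{-1/2}\ \text{ for }0\leq j\leq n.$$

\begin{lemma}\label{curve}
Let $t>0$, $m_i\to\infty$ and $\gamma_i\in\Gamma$. If
$$\liminf_{i\to\infty}\frac1{m_i}\log\Leb E(g_i,\gamma_i,m_i)\geq t-\kappa,$$
then there is $\mu\in\mathcal M^+(g,K)$ with $h(\mu)\geq t\chi(\mu)$.
\end{lemma}

\begin{proof}
Below, $\ell_n$ and $R_n$ refer to $g_i$ and $\gamma_i$, and $i$ is large.
\medskip

\noindent{\it Step 1 (A limit measure).}
A maximal $e^{-m_i}$-separated subset of $E(g_i,\gamma_i,m_i)$ has at least $e^{(t-o(1))m_i}$
points. Sort them by the first time $n$ at which $\ell_n\geq m_i$. We find $n_i\leq2Am_i$ and an
$e^{-m_i}$-separated set $X_i$ such that
\begin{equation}\label{Xi}
\#X_i\geq e^{(t-o(1))m_i},\qquad m_i\leq R_{n_i}\leq m_i+\log L\ \text{ on }X_i,
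\end{equation}
and $g_i^j\gamma_i(X_i)$ lies within $m_i^{-1/2}$ of $K$ for $0\leq j\leq n_i$. Since
$m_i\leq n_i\log L+C$, we have $n_i\to\infty$, and we may assume $m_i/n_i\to a\in(0,\infty)$.

Let $\nu_i$ be the uniform probability on $\hat\gamma_i(X_i)$. Passing to a subsequence, we may
assume that $\frac1{n_i}\sum_{j<n_i}(T_i^j)_*\nu_i$ converges to a probability $\rho$. It is
$T$-invariant and supported in $\pi^{-1}K$. By \eqref{record} and \eqref{Xi}, $\int\psi d\rho=a$. Set
$$Y_+=\left\{y\in Y\colon\liminf_{n\to\infty}\frac1nS_n\psi(y)>0\right\},\qquad
\mu_+=\pi_*(\rho|_{Y_+}).$$
We have $T^{-1}Y_+=Y_+$, so $\mu_+$ is $g$-invariant. As $\psi\geq0$, the Ergodic Theorem gives
\begin{equation}\label{plus}
\int_{Y\setminus Y_+}\psi d\rho=0\quad\text{and}\quad\int_{Y_+}\psi d\rho=a.
\end{equation}

\noindent{\it Step 2 (Entropy).}
We claim that $h(\mu_+)\geq ta$. Fix $\varepsilon>0$. Take $p\geq1/\varepsilon$ and $\zeta$ as in
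Lemma \ref{count}, and put $q_i=\lfloor n_i/p\rfloor$. Along a further subsequence,
$$\rho_i'=\frac1{q_i}\sum_{j<q_i}(T_i^{jp})_*\nu_i$$
converges to a $T^p$-invariant probability $\rho'$, and $\rho=\frac1p\sum_{l<p}T^l_*\rho'$.
Choose $\theta\in(0,1)$ with $\rho'\{S_p\psi=\theta\}=0$, and let $W=\{S_p\psi>\theta\}$. Choose a
finite Borel partition $\mathcal P$ of $M$ with $\pi_*\rho'$-null boundaries, whose elements meeting
$K_1$ have diameter at most $\zeta$. Then
$$\mathcal Q=\{Y\setminus W\}\cup\{W\cap\pi^{-1}P\colon P\in\mathcal P\}$$
is a finite partition of $Y$ with $\rho'$-null boundaries.

For large $i$, the function $\sum_{l<p}\psi_i\circ T_i^l$ is positive on $W\cap\pi^{-1}K_1$, and
at most $1$ on $\pi^{-1}K_1\setminus W$. Let $X$ be the set of $x\in X_i$ for which $\hat\gamma_i(x)$
lies in a given element of $\bigvee_{j<q_i}T_i^{-jp}\mathcal Q$. By \eqref{record}, $X$ satisfies the
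assumptions of Lemma \ref{count}. Moreover $R_{q_ip}\geq m_i-p\log L$ on $X_i$, and a set of diameter
$L^pe^{-m_i}$ contains at most $C_p$ points of $X_i$. Hence
$\#X\leq C_{\varepsilon,p}e^{\varepsilon pq_i}$, and by \eqref{Xi},
$$\liminf_{i\to\infty}\frac1{q_i}H_{\nu_i}\Big(\bigvee_{j<q_i}T_i^{-jp}\mathcal Q\Big)
\geq p(ta-\varepsilon).$$
Misiurewicz's inequality (see the proof of \cite[Theorem 8.6]{Wal82}) gives, for $1<l<q_i$,
$$\frac1{q_i}H_{\nu_i}\Big(\bigvee_{j<q_i}T_i^{-jp}\mathcal Q\Big)\leq
\frac1lH_{\rho_i'}\Big(\bigvee_{j<l}T_i^{-jp}\mathcal Q\Big)+\frac{2l}{q_i}\log\#\mathcal Q.$$
The image of $\rho_i'$ under $(T_i^{jp})_{j<l}\colon Y\to Y^l$ converges to the image of $\rho'$
under $(T^{jp})_{j<l}$, and products of elements of $\mathcal Q$ have null boundary for the latter.
So we may let $i\to\infty$, and then $l\to\infty$, to obtain
\begin{equation}\label{below}
h_{\rho'}(T^p,\mathcal Q)\geq p(ta-\varepsilon).
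\end{equation}

By \eqref{plus}, $\int_{Y\setminus Y_+}S_p\psi d\rho'=p\int_{Y\setminus Y_+}\psi d\rho=0$. Thus
$\rho'(W\setminus Y_+)=0$, and $\mathcal Q$ is trivial for the restriction of $\rho'$ to
$Y\setminus Y_+$. Put $\mu'=\pi_*(\rho'|_{Y_+})$. Since $\mathcal Q$ is coarser than
$\{W,Y\setminus W\}\vee\pi^{-1}\mathcal P$,
$$h_{\rho'}(T^p,\mathcal Q)=h_{\rho'|_{Y_+}}(T^p,\mathcal Q)\leq\log2+h_{\mu'}(g^p)
=\log2+p\,h(\mu_+).$$
The last equality holds because $\mu_+=\frac1p\sum_{l<p}g^l_*\mu'$, and all the measures
$g^l_*\mu'$ have the same entropy for $g^p$. With \eqref{below} this gives
$h(\mu_+)\geq ta-2\varepsilon$. The measure $\mu_+$ does not depend on $\varepsilon$, and the claim follows.
\medskip

\noindent{\it Step 3 (The exponent).}
By \eqref{plus} and Step 2, $\rho(Y_+)>0$ and $h(\mu_+)\geq t\int_{Y_+}\psi d\rho$. Almost every
ergodic component $\omega$ of $\rho|_{Y_+}$ has $\int\psi d\omega>0$, and the measures $\pi_*\omega$
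form an ergodic decomposition of $\mu_+$. Hence for some component $\omega$, the ergodic measure
$\mu=\pi_*\omega$ is supported in $K$ and satisfies
$$h(\mu)\geq t\int\psi d\omega>0.$$
By \eqref{cobound} and ergodicity, $u<\infty$ holds $\omega$-almost everywhere, and there
$S_n\psi-S_n\phi=u\circ T^n-u$. By recurrence this difference is bounded along a subsequence, at
almost every point. Therefore $\int\phi d\omega=\int\psi d\omega>0$. Since
$S_n\phi(x,v,u)=\log|D_xg^nv|$, the number $\int\phi d\omega$ is a Lyapunov exponent of $\mu$. By
(E1) it equals $\chi(\mu)$.
\end{proof}

\subsection{From curves to boxes}\label{boxes}
Let $Z(g,m)$ be the set of $x\in K$ for which there is $0\leq n\leq Am$ with
$$\|D_xg^n\|\geq e^m\quad\text{and}\quad g^jx\in K\ \text{ for }0\leq j\leq n.$$
Let $\mathcal N(g,m)$ be the least number of balls of radius $e^{-m}$ needed to cover $Z(g,m)$.
All our upper estimates come from the next lemma.

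\begin{lemma}\label{upper}
Let $t>0$ and $m_i\to\infty$. If
$$\liminf_{i\to\infty}\frac1{m_i}\log\mathcal N(g_i,m_i)\geq d-\kappa+t,$$
then there is $\mu\in\mathcal M^+(g,K)$ with $h(\mu)\geq t\chi(\mu)$.
\end{lemma}

\begin{proof}
Write $m=m_i$, with $i$ large. Divide $[0,1]^d$ into equal cubes $B=z_B+r[0,1]^d$, where
$e^{-m}\leq r\leq2e^{-m}$. For one of the embeddings $\xi$ of Sect.\ref{setting}, at least
$c\,\mathcal N(g_i,m)$ of the sets $\xi(B)$ meet $Z(g_i,m)$. Fix such a cube and a point
$x\in\xi(B)\cap Z(g_i,m)$, with corresponding time $n_0\leq Am$. Put
$$H_j(z)=g_i^j\xi(z_B+rz),\qquad z\in[0,1]^d.$$
We have $\|DH_0\|\leq Cr<1/m$ and $\|DH_{n_0}\|\geq cre^m>1/m$. Let $n\in[1,n_0]$ be the first time
with $\|DH_n\|\geq1/m$. For $j<n$ the image of $H_j$ has diameter at most $C/m$ and contains
$g_i^jx\in K$. Hence $\|DH_n\|\leq L/m$, and the images of $H_0,\ldots,H_n$ all lie within $C/m$ of $K$.

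For each fixed $k$, Lemma \ref{second} applies once $i$ is large. Since $n\leq Am$ and $k$ is arbitrary,
$\|D^2H_n\|\leq e^{o(m)}$, uniformly in $B$. At some point, one partial derivative of $H_n$ has norm at
least $1/(dm)$. It therefore has norm at least $1/(2dm)$ on a subcube of side $e^{-o(m)}$.

Put $m'=m-2\log m$. We have shown that $B$ contains a subcube of volume $e^{-(d+o(1))m}$ on which the
derivative of $g_i^n\circ\xi$ in one of the $d/\kappa$ variables has norm at least
$1/(2dmr)\geq e^{m'}$. Also $n\leq2Am'$ and $C/m\leq(m')^{-1/2}$. So on each coordinate curve $\gamma$
in that variable, the points of the subcube belong to $E(g_i,\gamma,m')$.

The same variable occurs for a fraction at least $1/d$ of the cubes. By Fubini's theorem there is
$\gamma_i\in\Gamma$ with
$$\Leb E(g_i,\gamma_i,m')\geq\mathcal N(g_i,m)e^{-(d+o(1))m}\geq e^{(t-\kappa-o(1))m'}.$$
Now apply Lemma \ref{curve}.
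\end{proof}

\subsection{Lower estimate of the dimension}
The next lemma adapts the argument of \cite{Man81}. It uses no regularity of holonomies.

\begin{lemma}\label{lower}
Let $\mu\in\mathcal M^+(g,K)$ with $\supp\mu\subset\interior K$. Then the set
$$\Lambda_\mu=\Big\{y\colon g^ny\in K\text{ for all }n\geq0,\quad
\lim_{n\to\infty}\frac1n\log\|D_yg^n\|=\chi(\mu)\Big\}$$
has Hausdorff dimension at least $d-\kappa+h(\mu)/\chi(\mu)$.
\end{lemma}

\begin{proof}
Write $h=h(\mu)$, $\chi=\chi(\mu)$, and let $0<\varepsilon<h$. By \eqref{kingman} there are $N\geq1$
and an ergodic component $\mu'$ of $\mu$ for $G=g^N$ such that
$\int\log\|DG\|d\mu'<N(\chi+\varepsilon)$. Its entropy for $G$ is $Nh$. Take $\delta>0$ so small that
the $2\delta$-neighborhood of $\supp\mu$ in $M$ lies in $K$, and
$$|Gy-Gy'|\leq e^{\varepsilon}\|D_xG\||y-y'|$$
whenever $x\in\supp\mu$ and $y,y'\in M$ are within $2\delta$ of $x$. Let $B_n(x)$ be the set of $x'$
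with $|G^jx-G^jx'|\leq3\delta$ for $0\leq j\leq n$. By (E3) and the Ergodic Theorem, after reducing
$\delta$ we find $C_0\geq1$ and a set $\Sigma\subset\supp\mu$ with $\mu'(\Sigma)>0$ such that for
$x\in\Sigma$ and $n\geq0$,
$$\mu'(B_n(x))\leq C_0e^{-nN(h-\varepsilon)},\qquad
\prod_{j<n}\|D_{G^jx}G\|\leq C_0e^{nN(\chi+\varepsilon)}.$$
We may assume that the disc $V(x)$ of (E2) exists for all $x\in\Sigma$. It is contained in $\Lambda_\mu$.

For each $x$, some real coordinate projection $\Pi\colon\mathbb F^{d'}\to\mathbb R^{d-\kappa}$ maps
$V(x)$ onto a set with nonempty interior. By countability there are one such $\Pi$, an open ball $O$,
and a set $\Sigma'\subset\Sigma$ of positive outer $\mu'$-measure such that $\Pi V(x)\supset O$ for all
$x\in\Sigma'$. Fix $w\in O$, and choose $y(x)\in V(x)\cap\Pi^{-1}w$ for each $x\in\Sigma'$.

Suppose $x,x'\in\Sigma'$ and $|y(x)-y(x')|\leq\delta C_0^{-1}e^{-nN(\chi+2\varepsilon)}$. By induction
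on $j\leq n$,
$$|G^jy(x)-G^jy(x')|\leq C_0e^{jN(\chi+2\varepsilon)}|y(x)-y(x')|\leq\delta,$$
and so $x'\in B_n(x)$. Put $s=(h-\varepsilon)/(\chi+2\varepsilon)$. It follows that for any set $U$ of
small diameter, the outer measure of $\{x\in\Sigma'\colon y(x)\in U\}$ is at most $C_1(\diam U)^s$, with
$C_1$ independent of $U$ and $w$. Summing over a cover, we see that the Hausdorff measure
$\mathcal H^s(\Lambda_\mu\cap\Pi^{-1}w)$ is bounded below by a positive constant for $w\in O$.
Eilenberg's inequality \cite[Theorem 7.7]{Mat95}, valid for arbitrary sets, states that
$$\int^*\mathcal H^s(\Lambda_\mu\cap\Pi^{-1}w)\,dw\leq C\,\mathcal H^{s+d-\kappa}(\Lambda_\mu).$$
Hence $\dim_H\Lambda_\mu\geq d-\kappa+s$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Persistence under perturbation}
We call $K$ \emph{isolating} if
$$\Omega=\bigcap_{n\in\mathbb Z}g^nK\subset\interior K.$$
For any open neighborhood $U$ of $\Omega$, compactness gives $n_0$ such that
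\begin{equation}\label{isolate}
\bigcap_{|n|\leq n_0}\tilde g^nK\subset U\quad\text{for all $\tilde g$ close to $g$.}
\end{equation}
In particular $K$ remains isolating. In case (F) perturbations are those of the vector field, and
$\Omega$ is invariant under the flow, since $g^\tau\Omega$ is a $g$-invariant subset of $K$ for small $|\tau|$.

\begin{lemma}\label{lsc}
If $K$ is isolating, then $\tilde g\mapsto t(\tilde g,K)$ is lower semi-continuous at $g$.
\end{lemma}

\begin{proof}
Let $\mu\in\mathcal M^+(g,K)$ and $0<\varepsilon<h(\mu)$. Since $\frac1N\log\|Dg^N\|$ converges boundedly
to $\chi(\mu)>0$ almost everywhere, there are $N$ and a smooth positive function $\varphi$ with
$$\varphi>\frac1N\log\|Dg^N\|\ \text{ on }K,\qquad\int\varphi d\mu<\chi(\mu)+\varepsilon.$$
The first inequality persists for $\tilde g$ close to $g$. By \eqref{kingman},
\begin{equation}\label{ratio}
t(\tilde g,K)\geq\frac{h(\tilde\mu)}{\int\varphi d\tilde\mu}\quad\text{for all }
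\tilde\mu\in\mathcal M^+(\tilde g,K).
\end{equation}
It suffices to find $\tilde\mu$ for which this ratio exceeds
$t_\varepsilon=(h(\mu)-\varepsilon)/(\chi(\mu)+\varepsilon)$.

In cases (S), (C), fact (E4) gives a horseshoe in $\interior K$ carrying an ergodic measure $\nu$ with
$h(\nu)/\int\varphi d\nu>t_\varepsilon$. By structural stability it is conjugate to a horseshoe of
$\tilde g$, by a map close to the identity. Take for $\tilde\mu$ the image of $\nu$.

In case (F) we use a time change. Averaging along the flow and taking ergodic components for the
time-one map preserve entropy and exponents of ergodic measures. So we may assume from the start that
$\mu$ is ergodic for the flow, and \eqref{ratio} also holds for flow-ergodic $\tilde\mu$. Let $\mathcal X$
be the vector field. Take a smooth function $\vartheta\geq0$, supported in $\interior K$ and equal to
$1/\varphi$ on a neighborhood $U$ of $\Omega$. By Abramov's formula, the flow of $\vartheta\mathcal X$ has
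an ergodic measure with entropy $h(\mu)/\int\varphi d\mu>t_\varepsilon$. By (E4) it has a horseshoe with
entropy $>t_\varepsilon$. By structural stability, so does $\vartheta\tilde{\mathcal X}$ for
$\tilde{\mathcal X}$ close to $\mathcal X$. This horseshoe contains no equilibrium, so $\vartheta>0$ on it.
It is thus a compact $\tilde{\mathcal X}$-invariant subset of $K$, and lies in $U$ by \eqref{isolate}. By
Abramov's formula again, it carries an ergodic measure $\tilde\mu$ for $\tilde{\mathcal X}$ with
$h(\tilde\mu)/\int\varphi d\tilde\mu>t_\varepsilon$.
\end{proof}

\section{Proofs of the theorems}
Sect.\ref{unstable} gives the formula for unstable sets of isolated invariant sets. Theorems A, B and C
are deduced from it in Sect.\ref{attractors}. Theorem D is proved in Sect.\ref{positive}, and
Sect.\ref{finite} treats finite smoothness.

\subsection{Formula for the dimension}\label{unstable}
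Let $f$ be of type (S), (F) or (C), and put $g=f^{-1}$. For an isolating compact set $K$ write
$$\Omega=\bigcap_{n\in\mathbb Z}f^nK,\qquad\Lambda=\bigcap_{n\geq0}f^nK,\qquad t^s=t(g,K).$$
Thus $\Lambda$ is the set of points whose forward $g$-orbits stay in $K$.

\begin{prop}\label{main}
Assume that $|\det Df^N|<1$ on $\Omega$ for some $N\geq1$. Then:
\begin{itemize}
\item[(a)] $\overline{\dim}_B\Lambda\leq d-\kappa+t^s$;
\item[(b)] if $h_{\rm top}(f|\Omega)>0$, then $\dim_H\Lambda=\dim_B\Lambda=d-\kappa+t^s$, and the
supremum defining $t^s$ is attained;
\item[(c)] $t^s$ is continuous at $f$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a relatively compact neighborhood $U$ of $\Omega$ with $|\det Dg^N|>1$ on $\overline U$. By
\eqref{isolate}, $g^n\Lambda\subset U$ for $n\geq n_0$. So $|\det Dg^n|$, and hence $\|Dg^n\|$, grows at a
uniform exponential rate on $\Lambda$. The same constants serve for $\tilde g$ close to $g$ and the
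corresponding set $\tilde\Lambda$. Therefore there is $A>0$ such that
\begin{equation}\label{all}
\tilde\Lambda\subset Z(\tilde g,m)\quad\text{for all large $m$ and all $\tilde g$ close to $g$.}
\end{equation}

Write $\overline{\dim}_B\Lambda=d-\kappa+t$. If $t\leq0$, (a) is clear. If $t>0$, then \eqref{all} and
Lemma \ref{upper} with $g_i=g$ give $\mu\in\mathcal M^+(g,K)$ with
\begin{equation}\label{attain}
t\leq h(\mu)/\chi(\mu)\leq t^s.
\end{equation}
This proves (a).

If $h_{\rm top}(f|\Omega)>0$, then $\mathcal M^+(g,K)\neq\emptyset$ by the variational principle. Its
elements are supported in $\Omega\subset\interior K$, and Lemma \ref{lower} gives
$\dim_H\Lambda\geq d-\kappa+t^s$. The Hausdorff dimension is at most the lower box dimension, so the
formula in (b) follows from (a). Then $t=t^s>0$, and the measure in \eqref{attain} attains the supremum.

Lower semi-continuity in (c) is Lemma \ref{lsc}. For upper semi-continuity, let $g_i\to g$ and
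$t(g_i,K)\to t>0$. Apply (b) to $g_i^{-1}$, for large $i$. By \eqref{all} there is $m_i\geq i$ with
$$\frac1{m_i}\log\mathcal N(g_i,m_i)\geq d-\kappa+t(g_i,K)-\frac1i.$$
Lemma \ref{upper} gives $t\leq t(g,K)$.
\end{proof}

\subsection{Attractors and Julia sets}\label{attractors}
If $fK\subset\interior K$, then $K$ is isolating and $\Omega=\Lambda$. Since
$\chi(\mu)=|\lambda^s(\mu)|$, the number $t(f^{-1},K)$ is the one in \eqref{ts}. When the entropy is
zero, $t^s=0$ and every ergodic measure attains the supremum.
\medskip

\noindent{\it Proof of Theorem A.}
In view of Proposition \ref{main}, it remains to show that an infinite attractor has
$\dim_H\Lambda\geq1$. Cover $\Lambda$ by finitely many closed discs $D_1,\ldots,D_l\subset K$. Then
$$\Lambda\subset f^nD_1\cup\cdots\cup f^nD_l\subset f^nK.$$
Along a subsequence, each $f^nD_j$ converges in the Hausdorff metric to a connected compact subset of
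$\Lambda$, and these $l$ limits cover $\Lambda$. One of them is not a point, so it has Hausdorff
dimension at least one. \qed
\medskip

\noindent{\it Proof of Theorem B.}
This is Proposition \ref{main} with $d=3$ and $\kappa=1$. \qed
\medskip

\noindent{\it Proof of Theorem C.}
Let $K^-$ be the set of points with bounded backward orbits. We use the filtration of Friedland and
Milnor \cite{FM89}. The set $K^-$ is closed. If $R$ is large, locally uniformly in the coefficients,
then all bounded orbits lie in $\interior K$, and a backward orbit which leaves $K$ tends to infinity.
Hence $K$ is isolating, $\Lambda=K^-\cap K$, and $K^-=\bigcup_{n\geq0}f^n\Lambda$.

Since $f^{-1}\Lambda\subset\Lambda$ and $f^{-1}$ expands volume, $\Lambda$ and $K^-$ have zero volume.
Thus $J^-=K^-$ and $\dim_HJ^-=\dim_H\Lambda$. The entropy of $f|\Omega$ is the logarithm of the degree
of $f$ \cite{Smi90}, which is positive. Apply Proposition \ref{main} with $d=4$ and $\kappa=2$. \qed

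\subsection{Points with a positive Lyapunov exponent}\label{positive}
We now take $g=f$ and $K=M$, so that $\chi=\lambda^u$ and $\kappa=1$.
\medskip

\noindent{\it Proof of Theorem D.}
Let $\beta>0$ and $A=2/\beta$. If $n$ is large and $\|D_xf^n\|\geq e^{\beta n}$, then
$x\in Z(f,\lfloor\beta n\rfloor)$. So each point of $\{\bar\lambda>\beta\}$ belongs to $Z(f,m)$ for
infinitely many integers $m$. Covering each $Z(f,m)$ by balls of radius $e^{-m}$, we obtain
$$\dim_H\{\bar\lambda>\beta\}\leq\limsup_{m\to\infty}\frac1m\log^+\mathcal N(f,m).$$
If the left side equals $d-1+t$ with $t>0$, Lemma \ref{upper} gives an ergodic measure with
\begin{equation}\label{last}
h(\mu)\geq t\lambda^u(\mu)>0.
\end{equation}
Letting $\beta\to0$ along a sequence proves the upper estimates in (a). The lower estimate is
Lemma \ref{lower}.

By (E1) and \cite{LY85}, an ergodic measure with positive entropy is SRB if and only if
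$h(\mu)=\lambda^u(\mu)$. If $\dim_H\{\bar\lambda>\beta\}=d$, then \eqref{last} with $t=1$ and (E1) give
such a measure. Conversely, given such a measure, Lemma \ref{lower} shows that
$\dim_H\{\bar\lambda>\beta\}=d$ for $0<\beta<\lambda^u(\mu)$. \qed

\subsection{Failure in finite smoothness}\label{finite}
Let $1\leq k<\infty$. We add small oscillations to a saddle connection, as in the familiar examples
showing that Yomdin's estimates \cite{Yom87} are sharp.

Take a smooth planar gradient flow with a trapping disc which contains exactly five equilibria: three
sinks and two saddles $P$, $Q$. Arrange that the divergence is negative at each of them, and that one
branch of $W^u(P)$ is a branch of $W^s(Q)$. Arrange also that, in coordinates $[-1,1]^2$ around $Q$, the
time-one map is $f_0(x,y)=(x/4,2y)$, and the connection meets this square in $(0,1]\times\{0\}$.

Let $n_0$ be large, and choose disjoint intervals $I_n\subset(0.6,0.9)$ of length $n^{-2}$ for
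$n\geq n_0$. Put $N_n=\lfloor2^{n/(k+1)}\rfloor$. Let $w$ vanish outside these intervals, and on $I_n$
let it consist of $N_n$ adjacent rescaled copies of a fixed bump function, of equal width and of height
$2^{-n}$. The $C^k$ norm of $w$ on $I_n$ is at most $C_k2^{-n}(n^2N_n)^k$, which tends to zero. So $w$ is
$C^k$, with small norm. Let $\Phi$ be a diffeomorphism which is $C^k$-close to the identity, is
supported in $(1/2,1)\times(-1,1)$, and maps $(x,0)$ to $(x,w(x))$. Set $f=\Phi\circ f_0$, and let
$\Lambda$ be its attractor in the disc.

For large $n_0$, the potential of the gradient flow still decreases strictly under $f$ away from the
five fixed points. Hence all invariant measures on $\Lambda$ are carried by these points, so $\Lambda$ is
dissipative and has zero entropy. Moreover $\Lambda$ consists of the sinks and the unstable curves of $P$
and $Q$, so $\dim_H\Lambda=1$.

The graph of $w$ over $I_n$ lies in $W^u(P)$, and $f^n(x,w(x))=(4^{-n}x,2^nw(x))$ on it. Thus $\Lambda$
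contains an arc of height one in each of $N_n$ adjacent vertical strips of width
$r_n=4^{-n}n^{-2}N_n^{-1}$. At least $cN_n/r_n$ balls of radius $r_n$ are needed to cover these arcs.
Therefore
$$\overline{\dim}_B\Lambda\geq1+\lim_{n\to\infty}\frac{\log N_n}{\log(1/r_n)}=1+\frac1{2k+3}.$$

\end{document}
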